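# Generic behavior of spherically symmetric Einstein–Yang–Mills black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long time dynamics of large solutions to the spherically symmetric, purely magnetic $SU(2)$ Einstein–Yang–Mills equations with a trapped sphere. These equations have infinitely many families of static "colored" black holes, which violate the no-hair conjecture. We prove that the conjecture holds for generic evolutions: for an open and dense set of characteristic data of finite mass, the exterior converges to a Schwarzschild solution. No smallness is assumed. The proof adapts the second radiation argument of Jia, Liu, Schlag and Xu. It rests on (i) a rigidity statement at the event horizon, which takes the place of the channel of energy inequality, and (ii) a late incoming pulse that makes any other final state release far more energy into the black hole than the pulse carries.

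## 1. Introduction

Fix radii $0<r_1<r_0$. Let $X$ be the Banach space of functions $w\in H^1_{\rm loc}([r_1,\infty))$ with finite norm
$$\|w\|_X:=\|w'\|_{L^2}+\|r^{-1/2}w\|_{L^4}.$$
This is the energy space for the spherically symmetric, purely magnetic $SU(2)$ Einstein–Yang–Mills system. In double null coordinates the metric and the connection are
$$-4A\,du\,dv+r^2d\omega^2,\qquad w\tau_1\,d\vartheta+(w\tau_2+\cot\vartheta\,\tau_3)\sin\vartheta\,d\varphi ,$$
where $A>0$, $r>0$ and $w$ depend on $(u,v)$. Put
$$f=w(1-w^2),\qquad q=(1-w^2)^2,\qquad Y=r^2/2,\qquad Z=\log (rA).$$
In suitable units the field equations are
$$Y_{uv}=-A\Big(1-\frac q{r^2}\Big),\qquad w_{uv}=\frac{Af}{r^2},\qquad Z_{uv}=\frac A{r^2}\Big(1-\frac{3q}{r^2}\Big),\tag{1.1}$$
together with the Raychaudhuri constraints
$$\partial_u\frac{r_u}A=-\frac{2w_u^2}{rA},\qquad \partial_v\frac{r_v}A=-\frac{2w_v^2}{rA}.\tag{1.2}$$
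We abbreviate (1.1) as $\Phi_{uv}=F(\Phi)$ with $\Phi=(Y,w,Z)$. Both $u$ and $v$ may be reparametrized, keeping $A\,du\,dv$ fixed. The Hawking mass $m$ is defined by $N:=1-2m/r=-r_ur_v/A$, and satisfies
$$m_u=\frac{q}{2r^2}r_u-\frac{r_v}Aw_u^2,\qquad m_v=\frac q{2r^2}r_v-\frac{r_u}Aw_v^2.\tag{1.3}$$
A sphere is *trapped* if $r_u<0$ and $r_v<0$ on it.

We prescribe data on the ingoing ray $v=0$, where $r=r_0-u\in[r_1,r_0]$, and on the outgoing ray $u=0$, where $r=r_0+v\in[r_0,\infty)$. Along any null ray parametrized by $r$, (1.3) reads
$$m_r=Nw_r^2+\frac q{2r^2}.\tag{1.4}$$
A datum is therefore a pair $d=(m(r_1),w)\in\mathbb R\times X$. Equation (1.4) gives $m$, and (1.2) with $A(0,0)=1/N$ gives $A$. The function $m$ depends continuously on $d$ in the supremum norm and has a finite limit $M(d)$ at infinity. Our phase space is the open set
$$\mathcal D:=\{d:\ 2m(r_1)>r_1,\ \text{ and }\ 2m(r)<r\text{ for }r\ge r_0\}.$$
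Thus the innermost sphere is trapped and the outgoing ray is untrapped. By (1.4), $m>0$ for such data.

Every $d\in\mathcal D$ produces a black hole. Its event horizon is a ray $\mathcal H=\{u=u_H\}$, along which $r$ increases to a limit $r_+(d)\le 2M(d)$ (Lemma 4.1). Since $r_u<0$, we may use $(v,r)$ as coordinates. With
$$S:=-A/r_u,\qquad B:=r_v=SN,$$
the metric becomes $-4S^2N\,dv^2+4S\,dv\,dr+r^2d\omega^2$. In these coordinates (1.4) holds, and
$$\begin{gathered}\frac{S_r}S=\frac{2w_r^2}r,\qquad (rB)_r=S\Big(1-\frac q{r^2}\Big),\\ (w_v+Bw_r)_r=-\frac{Sf}{r^2},\qquad m_v=\frac{w_v(w_v+2Bw_r)}S.\end{gathered}\tag{1.5}$$

We say that the solution *settles down to Schwarzschild* if, for one choice of sign and every $R>r_+$,
$$\lim_{v\to\infty}\Big(\|w(v,\cdot)\mp1\|_{H^1(I_v)}+\|2m(v,\cdot)-r_+\|_{L^\infty(I_v)}\Big)=0,\qquad I_v=[r(u_H,v),R].\tag{1.6}$$
If $v$ is normalized by $S=1/2$ on $\mathcal H$, the metric then converges to $-(1-r_+/r)dv^2+2\,dv\,dr+r^2d\omega^2$, uniformly for bounded $r$ and up to the horizon.

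Not all solutions behave in this way. The choice $w\equiv0$ gives the magnetic Reissner–Nordström black holes. There are also the colored black holes [2, 22], static solutions for which $w$ has any prescribed number of zeros and tends to $\pm1$ at infinity. Their existence was proved in [4, 19]. They carry no charge, so they contradict the no-hair conjecture. Our first result concerns their linearization; the precise form is Theorem 2.3.

**Theorem 1.1.** *Every asymptotically flat static black hole solution of (1.1)–(1.2) with nondegenerate horizon, other than Schwarzschild, has an exponentially growing mode within the purely magnetic ansatz.*

These modes are familiar from the numerical work that began with Straumann and Zhou [20]. The analytic count in [21] concerns perturbations of the other parity, which leave the ansatz. We include a short proof because we need the statement for all static solutions.

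Simulations [5, 18, 23] indicate that colored black holes occur only at thresholds, and that a generic black hole ends up as Schwarzschild. This expectation is the dynamical form of the no-hair conjecture for non-abelian fields. Our main result confirms it.

**Theorem 1.2.** *There is an open and dense set $\mathcal O\subset\mathcal D$ such that every solution with data in $\mathcal O$ settles down to Schwarzschild. Each $d\in\mathcal D$ is a limit of data in $\mathcal O$ that agree with $d$ on any prescribed bounded interval. If $d\in\mathcal O$ and $\int r\,w'^2\,dr<\infty$, then the final Bondi mass equals $r_+/2$.*

*Remark.* Only the far part of the outgoing ray is perturbed. The density statement therefore also applies to data on a complete light cone with regular vertex, whenever the development contains a trapped sphere. One takes as ingoing ray the ray through that sphere.

For a self-gravitating scalar field, where there is no hair, large data results of this type are due to Christodoulou [6] and to Dafermos and Rodnianski [10]. For Yang–Mills fields, the closest rigorous work that we know keeps the Schwarzschild metric fixed. In that setting Ghanem and Häfner [14] proved decay for small energy, and Häfner and Huneau [15] proved nonlinear instability of the static solutions. The generic behavior of large data was described numerically by Bizoń, Rostworowski and Zenginoğlu [3]. We know of no earlier theorem identifying the generic final state of the coupled system.

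Instability of the static solutions does not by itself give Theorem 1.2. A solution that approaches a colored black hole carries a large amount of radiation, and is not close to it in the energy space. After a perturbation it might also move on to another member of a continuum of colored black holes.

We deal with this using the central idea of Jia, Liu, Schlag and Xu [16], developed further in [17]. They consider a defocusing wave equation with a potential, and perturb a solution that scatters to an unstable steady state. The channel of energy inequality of Duyckaerts, Kenig and Merle [12] forces the perturbed solution to emit a *second* piece of radiation, long after the first and much larger than the perturbation. Counting energy then rules out the old final state.

Here the second radiation goes into the black hole, and the area of the horizon keeps the count. The argument has three parts.

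1. The flux through the horizon is finite. In suitably boosted Kruskal coordinates, this forces every late time limit to be static.
2. If some limit is not Schwarzschild, we construct a pulse that arrives after the first radiation has left. It increases $r_+$ by some $\Delta$ and has energy at most $\eta\Delta$, where $\eta$ is as small as we like.
3. The Penrose inequality $r_+\le2M$ bounds the total gain. The procedure stops after finitely many pulses, of total energy $O(\eta)$, and it can only stop at a solution that settles down to Schwarzschild.

In contrast with [16], we need neither finiteness nor nondegeneracy of the static solutions, and we construct no center-stable manifold. The device of proving genericity by creating trapped spheres from a perturbation of the outgoing ray goes back to Christodoulou [8].

### 1.1. Some open questions

Our pulses are small in the energy norm but lie far out. We do not prove density in weighted norms, nor that the data converging to colored black holes form manifolds of finite codimension, as in [16]. Both would require estimates for the difference of two solutions over infinite time. We also do not treat the general spherically symmetric connection, which has an electric component.

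Section 2 concerns static solutions. In Section 3 we construct the perturbation of an exact static solution. Section 4 treats the horizon and the late time limits, and Section 5 proves Theorem 1.2. Appendix A contains the local theory, and Appendix B the estimates for large $r$.

## 2. Static solutions

For $a\in\mathbb R$ and $b>0$, let $\Phi_{a,b}(s)$, $0\le s<s_*$, be the maximal smooth solution of
$$(s\Phi')'=-F(\Phi),\qquad r(0)=b,\quad w(0)=a,\quad A(0)=1.\tag{2.1}$$
This is the Volterra equation $\Phi(s)=\Phi(0)-\int_0^s\log(s/\sigma)F(\Phi(\sigma))\,d\sigma$. Its solution depends continuously on $(a,b)$, in $C^1$ on compact intervals.

The function $\Phi_{a,b}(-UV)$ solves (1.1) for $U\le0\le V$, $-UV<s_*$, with constant data on the axes. By Lemma A.1 it also solves (1.2). It is a static solution in Kruskal coordinates, and
$$N=\frac{sr'^2}A,\qquad \Big(\frac{r'}A\Big)'=-\frac{2w'^2}{rA},\qquad b\,r'(0)=k:=1-\frac{q(a)}{b^2}.\tag{2.2}$$
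For $a=\pm1$ it is the Schwarzschild exterior with horizon radius $b$.

Fix a mass bound $M_0$ and define
$$\Sigma:=\{(a,b):\ r'\ge0\text{ and }m\le M_0\text{ on }[0,s_*)\}.$$
This set is closed in $\mathbb R\times(0,\infty)$. We call its elements with $a\ne\pm1$ *hairy*.

Where $r'>0$ we use $r$ and the advanced time $t=\log V$ as coordinates. Then $S=A/r'$ and $B=sr'$, and (1.4), (1.5) hold with all time derivatives zero. We also write
$$x=\log s,\qquad \partial_x=B\partial_r,\qquad P=\frac{SB}{r^2}=\frac{sA}{r^2}.$$

The next lemma is the part of the classification of Breitenlohner, Forgács and Maison [4] that we need. The mass bound makes its proof short.

**Lemma 2.1.** *Let $(a,b)\in\Sigma\setminus\{(0,1)\}$. Then $r'>0$ on $[0,s_*)$, and one of the following holds.*

* *(Throat.) $r$ is bounded and $\liminf_{s\to s_*}N=0$.*
* *(Flat end.) $r\to\infty$, $s_*=\infty$ and $|w|\le1$. Both $S$ and $B$ tend to a limit $S_\infty\in(0,\infty)$, and $|w_r|\le6/r$ for $r\ge4M_0$.*

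*Proof.* If $r'(s_1)=0$, then (2.2) and $r'\geq 0$ give $r'=w'=0$ for $s\ge s_1$. By (2.1), $f=0$ and $q=r^2$ there, so $w=0$ and $r=1$. Uniqueness for (2.1) yields $(a,b)=(0,1)$, which is excluded.

Suppose $r$ is bounded and $\liminf N>0$. By (1.4), $w_r\in L^2$, so $w$, $\log S$ and $\log B$ are bounded near $s_*$. Since $dx=dr/B$, we get $s_*<\infty$. Then $A=SB/s$ is bounded above and below near $s_*$, and the solution continues past $s_*$. This is a contradiction.

Suppose $r\to\infty$. For $R\ge4M_0$ we have $N\ge1/2$ on $[R,\infty)$. Hence $\int_R^\infty w_r^2\,dr\le2M_0$ and $S_\infty\le eS(R)$. It follows that $B\to S_\infty$ and $s_*=\infty$.

If $w>1$ somewhere, there is a point, possibly $r=b$, where $w>1$ and $Bw_r\ge0$. From there on $(Bw_r)_r=-Sf/r^2>0$, which contradicts $w_r\in L^2$. By symmetry $|w|\le1$. Finally $Bw_r$ has a limit at infinity, which must be zero. So $Bw_r=\int_r^\infty Sf\rho^{-2}d\rho$, and the bound on $w_r$ follows. ∎

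**Lemma 2.2.** *Let $J\subset(0,\infty)\setminus\{1\}$ be compact. The set $K_J$ of hairy $(a,b)\in\Sigma$ with $b\in J$ is compact. There is $\delta>0$ such that $2\sup m>b+\delta$ for all $(a,b)\in K_J$.*

*Proof.* The set $K_J$ is bounded, because $k\ge0$. For compactness it suffices, by symmetry, to exclude a sequence $(a_j,b_j)\in K_J$ converging to $(1,b)$.

Consider first any solution with a flat end. By (1.4) and (1.5),
$$\frac{P_r}P=\frac2r\Big(w_r^2+\frac m{rN}-\frac q{2r^2N}-1\Big).\tag{2.3}$$
This is negative for $r\ge R$, where $R>4M_0$ depends only on $M_0$. Since $w_{xx}=-Pf$, we have $(w_x^2-Pq/2)_x=-P_xq/2\ge0$ there. The quantity $w_x^2-Pq/2$ tends to zero at infinity. Therefore
$$2r^2Nw_r^2\le q\qquad\text{for }r\ge R.\tag{2.4}$$

The solutions $\Phi_{a_j,b_j}$ converge locally to Schwarzschild. For large $j$ they reach radii beyond $R$, where $N\ge 1/2$, so they have flat ends. The quotients $(w_j-1)/(a_j-1)$ converge locally in $C^1$ to the regular solution of $(N\phi_r)_r=2\phi/r^2$ with $\phi(b)=1$, where $N=1-b/r$. This solution is $r^2/b^2$. In the limit (2.4) becomes $N\le1/2$ for $r>R$, which is false.

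For the last assertion, $m=b/2$ and $m_r=q(a)/(2b^2)>0$ at the horizon. Now use continuous dependence and compactness. ∎

For a solution with a flat end, set
$$\zeta=\frac{S_x}S=\frac{2Bw_r^2}r,\qquad \mathcal V=P(3w^2-1)+2\zeta_x.$$
This is the potential of the pulsation equation of [20, 22], which we derive in Section 3. By (1.5) and Lemma 2.1, $\mathcal V=O(e^x)$ as $x\to-\infty$ and $\mathcal V=O(x^{-2})$ as $x\to+\infty$.

**Theorem 2.3.** *If $(a,b)\in\Sigma$ is hairy and has a flat end, then $-\partial_x^2+\mathcal V$ has a negative eigenvalue on $L^2(\mathbb R)$.*

*Proof.* It suffices to find a bounded $\psi$ with $\psi_x\in L^2$ and
$$Q(\psi):=\int(\psi_x^2+\mathcal V\psi^2)\,dx<0.$$
Indeed, such a $\psi$ can be cut off at a large scale, and the essential spectrum is $[0,\infty)$. If $w\equiv0$, then $\mathcal V=-P$ and we take $\psi=1$. Otherwise $w$ is not constant.

*Step 1: the variables of [4].* Let a dot denote $d/d\tau=P^{-1/2}\partial_x=r\sqrt N\,\partial_r$, and put
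$$n=\sqrt N=\frac{\dot r}r,\qquad z=\frac{\dot S}S\geq 0,\qquad\gamma=\frac{\dot P}{2P},\qquad\kappa=\gamma+2n.$$
From $\sqrt P=Sn/r$ we get $\dot n=n(\kappa-n-z)$. We have $\partial_x^2=P(\partial_\tau^2+\gamma\partial_\tau)$ and $Z=\log(r^3P)-x$. So the three equations (2.1) become
$$\dot n+\kappa n=1-\frac q{r^2},\qquad \ddot w+\gamma\dot w+f=0,\qquad 2\dot\kappa-\dot n+\gamma(2\kappa-n)=\frac{3q}{r^2}-1.$$
Eliminating $q$ gives $\dot\kappa=1+nz-\kappa^2$. Since $\kappa\to+\infty$ at the horizon, it follows that $\kappa>1$ everywhere. Also $n<1$, because $m>0$. Consequently
$$\dot\gamma-3nz=1-\kappa^2-2n(\kappa-n)<0.\tag{2.5}$$

*Step 2: the test function.* Let $y=\dot w$ and $\psi=Sy$. The functions $y$, $\dot y$, $z$ and $S$ are bounded. At the horizon this follows from smoothness in $s$, and at infinity from Lemma 2.1 and (2.3). Hence $\psi$ is bounded and $\psi_x=O(\sqrt P)\in L^2$. The boundary terms below vanish because $P$ and $\zeta$ tend to zero at both ends.

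Differentiating the equation for $w$ gives
$$-\frac d{d\tau}(\sqrt P\,\dot y)+\sqrt P(3w^2-1)y=\sqrt P\,\dot\gamma\, y.$$
Multiply by $S^2y$ and integrate:
$$\int\big(\dot\psi^2+(3w^2-1)\psi^2\big)\sqrt P\,d\tau=\int(z^2+\dot\gamma)\psi^2\sqrt P\,d\tau.$$
Next, $2\psi^2=Sr^3\zeta$ and $\zeta=z\sqrt P$. Therefore
$$\int2\dot\zeta\psi^2\,d\tau=-\frac12\int(z+3n)Sr^3\zeta^2\,d\tau=-\int(z^2+3nz)\psi^2\sqrt P\,d\tau.$$
Adding the two identities gives $Q(\psi)=\int(\dot\gamma-3nz)\psi^2\sqrt P\,d\tau$, which is negative by (2.5). ∎

## 3. Construction of the unstable perturbation

Fix a hairy $(a,b)\in\Sigma$ with a flat end. In this section a bar marks the static solution where confusion could arise. Let $-\lambda^2$, with $\lambda>0$, be an eigenvalue given by Theorem 2.3.

We prescribe the growing mode on the horizon and solve *outward*, to find the incoming wave that produces it. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$. For $L\ge2$ put
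$$V_0=e^{-L},\qquad h(t)=\chi(t+L)e^{2\lambda t},\qquad H(V)=h(\log V).$$
On the half-strip $\Pi=(-\infty,0]\times[V_0,1]$ we pose the following data. On $V=V_0$ we take the static solution. On $U=0$ we take
$$A=1,\qquad w=w(0,V_0)+\epsilon H,\qquad r_{VV}=-2w_V^2/r,\tag{3.1}$$
where $r$ and $r_V$ keep their unperturbed values at $V_0$.

**Theorem 3.1.** *There are $c_0,C_0>0$, depending only on $(a,b)$, such that for $L\ge2$ and $0<\epsilon<\epsilon_0(L)$ this problem has a smooth solution $\Phi^\epsilon$ on $\Pi$ with the following properties.*

1. *It contains a trapped sphere of radius greater than $b+2c_0\epsilon^2$.*
2. *For all sufficiently large $U_1$, along the outgoing segment $U=-U_1$ we have $r_V>0$, the radius increases by less than $C_0L$, and $\|w_r\|_{L^2(dr)}<C_0\,\epsilon\,e^{-\lambda L}$.*

*Proof. Step 1: existence.* The difference $\Psi=\Phi^\epsilon-\bar\Phi$ must solve
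$$\Psi(U,V)=\Psi(0,V)-\int_{V_0}^V\!\int_U^0\big(F(\bar\Phi+\Psi)-F(\bar\Phi)\big).\tag{3.2}$$
We work in the space of continuous functions with finite norm $\sup_V\|\Psi\|_V$, where
$$\|\Psi\|_V=\sup_{U\le0}\big(|\Psi_1|/\bar r+|\Psi_2|+|\Psi_3|\big)(U,V).$$
Recall that $\bar r\ge b$ and $|\bar w|\le1$. Evaluated at $\bar\Phi+\Psi$, the quantities $F_1/\bar A$, $\bar r^2F_2/\bar A$ and $\bar r^2F_3/\bar A$ are thus smooth functions of $(\Psi_1/\bar r,\Psi_2,\Psi_3)$ near zero, with derivatives bounded uniformly on $\Pi$. Moreover
$$\bar A\,|dU|=\bar S\,d\bar r/V\le C_L\,d\bar r.$$
So the integral in (3.2) defines a smooth map near the origin of our space. Its derivative $\mathcal K$ at the origin satisfies $\|\mathcal K\Psi\|_V\le C_L\int_{V_0}^V\|\Psi\|_{V'}dV'$, and hence $I+\mathcal K$ is invertible. The implicit function theorem gives a solution depending smoothly on $\epsilon$. It is smooth in $(U,V)$ as well, because the data are.

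The formula $\Phi_V(U,V)=\Phi_V(0,V)-\int_U^0F$ and the same bounds show that
$$r-\bar r=O_L(\epsilon),\qquad r_V-\bar r_V=O_L(\epsilon)\qquad\text{on }\Pi.\tag{3.3}$$
They also show that $Vw_V$ converges uniformly, as $U\to-\infty$, to a function $G^\epsilon(t)$ that depends smoothly on $\epsilon$ in $C([-L,0])$. We have $G^0=\lim B\bar w_r=0$.

*Step 2: the linearized equation.* Let $\phi$ be the derivative of $w$ with respect to $\epsilon$ at $\epsilon=0$, taken at fixed $(t,r)$. In Kruskal coordinates $\phi=\partial_\epsilon w-\bar w_r\partial_\epsilon r$. In the rest of this step all coefficients are static.

The perturbation vanishes near $t=-L$. So the last equation in (1.5) shows that the first variation of $m$ is $2Nw_r\phi$. If $\sigma$ is the first variation of $\log S$, then $\sigma_r=4w_r\phi_r/r$, and the first variation of $B$ is $B(\sigma-4w_r\phi/r)$. The wave equation in (1.5) now gives
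$$(\phi_t+B\phi_r)_r+\Big(Bw_r\sigma-\frac{4Bw_r^2}r\phi\Big)_r=-\frac{Sf}{r^2}\sigma+\frac{S(3w^2-1)}{r^2}\phi.$$
Use $(Bw_r)_r=-Sf/r^2$ and the formula for $\sigma_r$, and multiply by $B$. The result is
$$\partial_xD\phi=\mathcal V\phi,\qquad D:=\partial_t+\partial_x=V\partial_V.\tag{3.4}$$
On $U=0$ we have $\partial_\epsilon r=0$, so $\phi=h$ there. As $x\to\infty$, both $w_r$ and $\partial_xw_r$ tend to zero. With (3.3) this gives $D\phi\to\partial_\epsilon G^\epsilon|_{\epsilon=0}$.

*Step 3: the incoming wave is small.* Let $\psi$ be an eigenfunction for $-\lambda^2$. Since $\mathcal V\in L^1$, we can normalize it by $e^{-\lambda x}(\psi,\psi')\to(1,\lambda)$ as $x\to-\infty$. Then $\phi_0=e^{2\lambda t-\lambda x}\psi(x)$ solves (3.4) and equals $e^{2\lambda t}$ on the horizon. Also $D\phi_0\to0$ as $x\to+\infty$.

Extend $\phi$ by zero to $t\le-L$, and set $\xi=\phi-\phi_0$. For $t\le0$,
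$$D\xi(t,x)=\frac d{dt}\big(h-e^{2\lambda t}\big)+\int_{-\infty}^x\mathcal V\xi\,dx',\qquad \xi(t,x)=\int_0^\infty D\xi(t-y,x-y)\,dy.$$
The function $h-e^{2\lambda t}$ vanishes for $t\ge1-L$. Hence the finite quantity
$$E(x)=\sup_{t\le0,\ x'\le x}e^{-\lambda t}|D\xi(t,x')|$$
satisfies $E(x)\le Ce^{-\lambda L}+\lambda^{-1}\int_{-\infty}^x|\mathcal V|E$. By Gronwall's inequality $E\le Ce^{-\lambda L}$, with $C$ independent of $L$. Letting $x\to\infty$, we obtain
$$\|G^\epsilon\|_{L^2(dt)}\le C\epsilon e^{-\lambda L}+O_L(\epsilon^2).$$
For small $\epsilon$ and large $U_1$, (3.3) gives $S_\infty/2<Vr_V<2S_\infty$ on $U=-U_1$. On that segment $\int w_r^2\,dr=\int(Vw_V)^2(Vr_V)^{-1}dt$. This proves (2).

*Step 4: the trapped sphere.* Put
$$I_0=\int_{V_0}^1H'^2\,dV,\qquad I_1=\int_{V_0}^1VH'^2\,dV=\int_{-L}^0h'^2\,dt.$$
Then $I_0\ge I_1\ge\lambda(1-e^{-4\lambda})$. On $U=0$, (3.1) gives $Y_{VV}=-2\epsilon^2H'^2+O_L(\epsilon^4)$. For $|U|=O_L(\epsilon^2)$ we have
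$$Y_{UV}=-k+O_L(\epsilon),\qquad Y(U,V_0)=b^2/2+k|U|V_0+O_L(\epsilon^4),$$
where $k>0$ by Lemma 2.1. Integrating,
$$Y_V(U,1)=-2\epsilon^2I_0+k|U|+O_L(\epsilon^3),$$
$$Y(U,1)=b^2/2-2\epsilon^2(I_0-I_1)+k|U|+O_L(\epsilon^3).$$
Choose $U<0$ with $k|U|=\epsilon^2(2I_0-I_1)$. At this point $r_U<0$ and
$$Y_V=-\epsilon^2I_1+O_L(\epsilon^3)<0,\qquad r=b+\epsilon^2I_1/b+O_L(\epsilon^3).$$
This proves (1) with $c_0=\lambda(1-e^{-4\lambda})/(3b)$. ∎

## 4. The event horizon and rigidity of late time limits

The *development* of $d\in\mathcal D$ is the union of all rectangles $[0,u]\times[0,v]$ on which the solution exists. On $u=0$ we have $r_u=-AN<0$. By (1.2), $r_u<0$ everywhere, and $S$ is nonincreasing in $u$.

The next lemma follows the lines of Dafermos [9]. We write $M=M(d)$.

**Lemma 4.1.** *There is $u_H\in(0,r_0-r_1)$ such that the development contains $\mathcal E=[0,u_H]\times[0,\infty)$, and the following hold.*

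1. *On $\mathcal E$ we have $r_v\ge0$, $m_u\le0\le m_v$ and $0<m\le M$. On each ray $u<u_H$ we have $r_v>0$ and $r\to\infty$.*
2. *If $r_v>0$ on a rectangle $[0,u]\times[0,v]$ of the development and $r(u,v)>2M$, then $u<u_H$.*
3. *Along $\mathcal H=\{u=u_H\}$, $r$ tends to a limit $r_+\in(r_1,2M]$. Every trapped sphere has radius less than $r_+$.*
4. *$\mathcal H$ has infinite affine length, and $N\to0$ along it.*

*Proof. Step 1: continuation.* Suppose the solution exists on a bounded rectangle with corner at the origin, except possibly on one of its future sides, and that $r_v\ge0$. Then $r$ is bounded and $r\ge r_1$. By (1.3), $m_u\le0\le m_v$, and so $0<m\le M$. On each ingoing ray, (1.4) gives
$$\int A(1+q)\,du\le S(0,v)\int(1+q)\,dr\le C.$$
Thus $F(\Phi)$ is integrable, and $\Phi$ stays in a compact subset of the domain of $F$. By Lemma A.1 the solution extends to the closed rectangle and beyond.

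*Step 2: escaping rays.* Call $u$ *escaping* if the development contains $[0,u]\times[0,\infty)$ and $r(u,\cdot)\to\infty$. All earlier rays then escape too, and $r_v>0$ on them by (1.2).

Assume the hypothesis of (2), and continue the rectangle in the $v$ direction. As long as $r_v>0$, we have $N\ge1-2M/r(u,v)>0$ in the new part. By Step 1 the rectangle therefore continues forever with $r_v>0$. By (1.4) and (1.5), $\log S$ has uniformly bounded variation along the new ingoing segments, and $S(0,\cdot)=1/N\ge1$. So $r_v=SN$ is bounded below, and $u$ is escaping.

The hypothesis of (2) is an open condition on $u$, and it holds for small $u$ with a suitable $v$. Let $u_H$ be the supremum of the escaping values. Then $u_H>0$ and (2) holds. The trapped initial sphere gives $u_H<r_0-r_1$. Step 1 shows that $\mathcal H$ lies in the development, and (1) follows.

If $r>2M$ at a point of $\mathcal H$, then $N>0$ there. By (1.2), $r_v>0$ on $\mathcal H$ up to that point, which contradicts (2). A trapped sphere $(u,v)$ has $u>u_H$, so $r(u,v)<r(u_H,v)\le r_+$. This proves (3).

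*Step 3: completeness.* Replace $v$ by a coordinate $V\in[0,V_*)$ in which $A=1$ on $\mathcal H$. There $r_{VV}=-2w_V^2/r$ and $r_V\ge0$, so $w_V\in L^2$. If $V_*<\infty$, then $\Phi|_{\mathcal H}$ extends continuously to $V_*$. By Lemma A.1, $r$ is then bounded on $[u_H-\delta,u_H]\times[0,V_*)$ for small $\delta$. This contradicts (1).

So $V_*=\infty$. Since $r$ is concave, nondecreasing and bounded on $\mathcal H$, we have $Vr_V\to0$. By (1.1), $\partial_V(-rr_u)\le1$. Hence $N=-r_ur_V\le C(1+V)r_V\to0$. ∎

For $p=(u_H,v)\in\mathcal H$ put $\nu=\sqrt{N(p)}+(1+v)^{-1}$. The *Kruskal chart at $p$* is the double null chart $(U,V)$ centered at $p$ in which $A=1$ on both axes and $r_U(p)=-\nu$. In this chart $r_V(p)=N(p)/\nu\le\nu$, so both null derivatives of $r$ are small.

The following statement replaces the channel of energy inequality. It uses the principle, familiar from black hole rigidity [13], that trivial data on a bifurcate null surface generate a stationary solution.

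**Proposition 4.2.** *Let $M(d)\le M_0$. Then $w$ is bounded on $\mathcal H$. Suppose $p_j\in\mathcal H$ tend to infinity and $w(p_j)\to a$. Then $(a,r_+)\in\Sigma$. In the Kruskal charts at $p_j$, the solution converges to $\Phi_{a,r_+}(-UV)$ on every rectangle $[-U_1,0]\times[0,1]$ with $U_1<s_*$. The convergence is uniform for $\Phi$, $r_U$, $r_V$ and $m$, and holds in $H^1$ for $w$ on each null segment.*

*Proof.* On $U=0$, (1.2) gives $0\le r_V\le\nu$ and $\int_0^\infty w_V^2\,dV\le M\nu$. By (1.1),
$$0<-Y_U(0,1)=\nu\,r(p)+\int_0^1\Big(1-\frac q{r^2}\Big)dV.$$
So $q$ is bounded at some point of this segment. Since $\nu\to0$, $w(p)$ stays bounded.

On $V=0$, $U\le0$, we have $r_{UU}=-2w_U^2/r$, and hence
$$-\nu\le r_U<0,\qquad\int 2w_U^2\,r^{-1}\,dU\le\nu.$$
This ray extends back to radius $r_0+v$, so its length in $U$ tends to infinity.

Thus on bounded parts of both axes, $r\to r_+$ in $C^1$ and $w\to a$ in $H^1$. Lemma A.1 and (A.1) give the convergence. The inequalities $r_V\ge0$ and $m\le M_0$ pass to the limit. ∎

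**Corollary 4.3.** *Either the solution settles down to Schwarzschild, or $w|_{\mathcal H}$ has a limit point $a\ne\pm1$ at infinity.*

*Proof.* The set of limit points is nonempty and connected. If the second alternative fails, then $w$ converges to $1$ or to $-1$ along $\mathcal H$, and every limit in Proposition 4.2 is the same Schwarzschild solution.

On the side $V=1$ of the rectangle, $r_U$ is bounded away from zero, and $r$ exceeds any given $R$ once $U_1$ is large. So (1.6) holds along these ingoing rays. The ray $V=1$ lies to the future of $p$ and depends continuously on $p$. Every late ingoing ray is therefore of this form, with $p\to\infty$ as the ray goes to infinity. ∎

## 5. Second radiation and the generic final state

A *pulse* is a function $g\in H^1$ with compact support in $(r_0,\infty)$. We write $d+g$ for the datum in which $w$ is replaced by $w+g$, and set
$$\operatorname{cost}(g)=\int\big(g'^2+r^{-2}g^4\big)\,dr.$$
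The cost is additive over disjoint supports, and $\|g\|_X\to0$ as $\operatorname{cost}(g)\to0$. By (1.4), pulses of bounded cost give uniformly bounded mass functions. Hence $d+g\in\mathcal D$ when such a pulse is supported far enough out.

We first show that an almost trapped sphere can be trapped at small cost. This is a simple case of the mechanism of Christodoulou [7].

**Lemma 5.1.** *Let $d\in\mathcal D$ and $0<\beta\le1$. Let $p=(u,v)\in\mathcal E$ satisfy $r(p)-2m(p)<\beta$, and let $\rho=r_0+v$ be sufficiently large in terms of $d$. For every $r_2<r(p)$ there is a pulse $g$, supported in $[\rho,\rho+1]$ and of cost at most $2\beta$, such that the development of $d+g$ contains a trapped sphere of radius greater than $r_2$.*

*Proof.* Take $g_0\in C_c^\infty(0,1)$ with $\int g_0'^2=\beta$, and let $g=\sqrt\delta\,g_0((r-\rho)/\delta)$. Its cost tends to $\beta$ as $\delta\to0$.

Across the support of $g$ on $u=0$, the functions $r$ and $w$ change by $o(1)$. By (1.2), $\log A$ increases monotonically by $\theta+o(1)$, where $\theta=2\beta/\rho$. By Lemma A.1(b), the new solution exists on $[0,u]\times[v,v+\delta]$. On the last ingoing ray, $(r,w,A)$ differs by $o(1)$ from the old values of $(r,w,e^\theta A)$ on the ray through $p$. Integrating the first equation of (1.1) in $u$ gives
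$$Y_v^{\rm new}(u,v+\delta)=\rho-e^\theta\big(\rho-Y_v(p)\big)+o(1)\le-2\beta+e^\theta Y_v(p)+o(1).$$
Here $Y_v(p)=S(p)\,(r-2m)(p)\le\beta/N(0,v)$. For large $\rho$ we have $e^\theta/N(0,v)<2$. So the sphere $(u,v+\delta)$ is trapped for small $\delta$, and its radius is $r(p)+o(1)$. ∎

The next theorem is the counterpart of the second radiation estimate of [16]. For a flat end, the pulse only triggers the instability, and the energy absorbed by the black hole comes from the hair.

**Theorem 5.2.** *Let $(a,b)\in\Sigma\setminus\{(0,1)\}$ be hairy, and let $0<\eta<1$. There are $\Delta\in(0,1)$ and a neighborhood $\mathcal N$ of $(a,b)$ with the following property. Suppose $d\in\mathcal D$, $M(d)\le M_0$, and $(a',r_+(d))\in\mathcal N$ for some limit point $a'$ of $w|_{\mathcal H}$. Then there are pulses $g$, supported arbitrarily far out, with*
$$\operatorname{cost}(g)\le\eta\Delta,\qquad r_+(d+g)>r_+(d)+\Delta.$$

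*Proof.* We will take $\mathcal N$ so small that $r_+(d)<b+\Delta$. By Lemma 4.1(3), it then suffices to produce a trapped sphere of radius greater than $b+2\Delta$.

*Case 1: $\Phi_{a,b}$ has a throat.* Choose $\Delta\in(0,1)$ with $b+2\Delta<\sup r$. By Lemma 2.1 there is $s<s_*$ at which
$$r>b+2\Delta,\qquad r-2m<\eta\Delta/2.$$
These inequalities persist for parameters in a small neighborhood $\mathcal N$. By Proposition 4.2 they hold at points of $\mathcal E$ with arbitrarily large $v$. Apply Lemma 5.1 with $\beta=\eta\Delta/2$.

*Case 2: $\Phi_{a,b}$ has a flat end.*

*Step 1: parameters.* With the constants of Theorem 3.1, we make three choices in turn.

* Choose $L\geq 2$ with $20C_0^2e^{-2\lambda L}\le\eta c_0$.
* Choose $\epsilon<\epsilon_0(L)$ so that $\Delta:=c_0\epsilon^2<1$ and $\alpha:=C_0\epsilon e^{-\lambda L}<1$.
* Choose $U_1$ so large that Theorem 3.1(2) holds, and that every $R$ near $\bar r(-U_1,V_0)$ satisfies $R\ge R_*$ and $C_*R^{-1/4}\le\alpha$. Here $R_*$ and $C_*$ come from Lemma B.1 with $\ell_0=C_0L$.

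*Step 2: the near region.* Take $p_j\in\mathcal H$ tending to infinity with $w(p_j)\to a'$, and work in the Kruskal chart at $p_j$. On the rectangle $[-U_1,0]\times[V_0,1]$ we pose new data. On $V=V_0$ we take the given solution, and on $U=0$ we take (3.1).

By Proposition 4.2, these data are as close as we wish to those of $\Phi^\epsilon$, provided $\mathcal N$ is small and $j$ is large. The same holds for $r_V$ and $w_V$ on $U=0$, in the supremum norm. By Lemma A.1, the new solution exists on the rectangle, and $\Phi$, $r_V$, $w_V$ are uniformly close to their values for $\Phi^\epsilon$.

The conclusions of Theorem 3.1 are strict inequalities, so they persist. The new solution has a sphere with $r_V<0$ and $r>b+2\Delta$. On its side $U=-U_1$, the radius increases by less than $\ell_0$ and $\|w_r\|_{L^2}<\alpha$. We also have $|w(-U_1,V_0)|\le2$. The neighborhood $\mathcal N$ needed here does not depend on $d$.

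*Step 3: the far region.* Lemma B.1 continues the new solution from the side $U=-U_1$ back to $u=0$. Along the ingoing ray $V=V_0$ it joins the given solution, as described at the end of Appendix A.

Let $\rho_j\to\infty$ be the radius at which this ingoing ray meets $u=0$. We have obtained a solution on a rectangle with corner at the origin. Its data agree with $d$ for $r\le\rho_j$. On a further interval $[\rho_j,\rho_j+\ell]$, with $\ell\le2\ell_0$, they are given by a function $\tilde w$ with $\|\tilde w'\|_{L^2}\le3\alpha$.

Set $g=\tilde w-w$ on this interval. Extend $g$ by even reflection across $\rho_j+\ell$, and then by zero. As $j\to\infty$, the $L^2$ norm of $w'$ on the interval tends to zero, and so does $\int r^{-2}g^4$. Hence, for large $j$,
$$\operatorname{cost}(g)\le18\alpha^2+o(1)\le20\alpha^2\le\eta\Delta.$$
By uniqueness, the development of $d+g$ contains the sphere from Step 2, and that sphere is trapped. ∎

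*Proof of Theorem 1.2.* Let $\mathcal O$ be the interior of the set of data whose solutions settle down to Schwarzschild. Let $\mathcal U\subset\mathcal D$ be an open neighborhood of a given datum. We may assume that $M<M_0$ on $\mathcal U$ for some $M_0$. We must show that $\mathcal U$ meets $\mathcal O$.

*Step 1: truncation.* Since $\int r^{-2}w^4\,dr<\infty$, we have $\liminf_{R\to\infty}w(R)^4/R=0$. Replace $w$ by the constant $w(R)$ on $[R,\infty)$, for a suitable large $R$. This gives $d_0\in\mathcal U$ for which $w'$ has compact support. Choose $\eta\in(0,1/5)$ so that
$$\operatorname{cost}(g)\le(2M_0+11)\eta\quad\Longrightarrow\quad d_0+g\in\mathcal U.\tag{5.1}$$

*Step 2: removing the hair.* Let $J=\{b\in[r_1,2M_0]:|b-1|\ge\eta\}$. By Lemma 2.2, finitely many neighborhoods from Theorem 5.2 cover $K_J$. The corresponding gains $\Delta$ have a positive minimum.

Given $d_i\in\mathcal U$, we define $d_{i+1}$ by adding a pulse supported beyond all previous ones, according to the following rules.

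(a) Suppose $|r_+(d_i)-1|<\eta$. On a late ingoing ray take the point of radius $r_++4\eta$. There $r-2m<5\eta$, because $2m\to r_+$ on $\mathcal H$ and $m_u\le0$. Lemma 5.1 gives a pulse of cost at most $10\eta$ with $r_+(d_{i+1})>r_+(d_i)+3\eta>1+\eta$.

(b) Suppose $r_+(d_i)\in J$ and the solution does not settle down to Schwarzschild. By Corollary 4.3 and Proposition 4.2, it has a limit point $(a',r_+(d_i))\in K_J$. Theorem 5.2 gives a pulse of cost at most $\eta\Delta_i$ with $r_+(d_{i+1})>r_+(d_i)+\Delta_i$. Here $\Delta_i$ is one of the finitely many gains.

(c) Otherwise we stop.

Since $r_+$ increases at each step, rule (a) is used at most once. Since $r_+(d_i)\le2M_0$, the gains of the steps before the $i$-th add up to at most $2M_0$. The total cost up to and including the $i$-th step is thus at most $10\eta+\eta(2M_0+1)$. By (5.1), $d_{i+1}\in\mathcal U$.

The gains are bounded below, so the procedure stops. We arrive at $d_*\in\mathcal U$ whose solution settles down to Schwarzschild. Its function $w'$ has compact support, and $b_*:=r_+(d_*)\ne1$.

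*Step 3: an open set near $d_*$.* By Lemma 2.2 there is $\delta>0$ such that every hairy $(a,b)\in\Sigma$ with $|b-b_*|\le\delta$ satisfies
$$2\sup m>b+\delta.\tag{5.2}$$
Let $M_B(u)=\lim_{v\to\infty}m(u,v)$ be the Bondi mass of a ray $u<u_H$. By Lemma B.2 there are $u_1$ and an open neighborhood $\mathcal U_1\subset\mathcal U$ of $d_*$ on which
$$u_1<u_H,\qquad 2M_B(u_1)<b_*+\delta/2.$$
Apply Lemma 5.1 to $d_*$ at a late point of its horizon, with small $\beta$. This gives a datum in $\mathcal U_1$ whose development has a trapped sphere of radius greater than $b_*-\delta/2$. By Lemma A.1, such a sphere persists on an open neighborhood $\mathcal U_2\subset\mathcal U_1$ of that datum.

Let $d\in\mathcal U_2$. For $u_1\le u\le u_H$ we have $m\le M_B(u_1)$. Together with Lemma 4.1, this gives $|r_+(d)-b_*|<\delta/2$. On the rectangles of Proposition 4.2, $r$ is bounded and $v\to\infty$, so they eventually lie in $\{u>u_1\}$. Every static limit of the solution therefore satisfies
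$$2\sup m\le b_*+\delta/2<r_+(d)+\delta.$$
By (5.2), no limit is hairy. By Corollary 4.3, the solution settles down to Schwarzschild. Hence $\mathcal U_2\subset\mathcal O$.

The truncation and all the pulses can be placed beyond any prescribed radius. The statement on the Bondi mass is Lemma B.2(1). ∎

## Appendix A: The characteristic initial value problem

The map $F$ is smooth on $\mathcal S=(0,\infty)\times\mathbb R^2$. Let $(u_0,v_0)$ be any of the four corners of a closed rectangle, with data given on the two sides through it. Set $\Phi_0(u,v)=\Phi(u,v_0)+\Phi(u_0,v)-\Phi(u_0,v_0)$. A solution is a continuous $\mathcal S$-valued function with
$$\Phi=\Phi_0+\int_{u_0}^u\int_{v_0}^vF(\Phi).$$
It satisfies
$$\Phi_v(u,v)=\Phi_v(u_0,v)+\int_{u_0}^uF(\Phi)\,du',\tag{A.1}$$
and the symmetric identity for $\Phi_u$.

Our data always have $w\in H^1$, $Z\in W^{1,1}$ and $Y\in W^{2,1}$. By (A.1) the same holds on every null segment, and $r_u$, $r_v$, $m$ are continuous. Higher regularity propagates in the same way.

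**Lemma A.1.**

(a) *There is at most one solution. If it exists, then uniformly close data have a uniformly close solution on the same rectangle.*

(b) *Suppose $\Phi_0$ takes values in a compact set $K\subset\mathcal S$, and the area of the rectangle is small in terms of $K$. Then the solution exists, and $|\Phi-\Phi_0|\le C_K\cdot\text{area}$.*

(c) *A solution on a half-open rectangle with values in a compact subset of $\mathcal S$ extends to the closure, and further if the data do.*

(d) *If each constraint in (1.2) holds on the side tangent to it, then both hold everywhere.*

*Proof.* Part (b) is the contraction principle in $C^0$. In (c), the integral equation gives a continuous extension, and (b) adds a thin strip. Gronwall's inequality bounds the difference of two solutions by the difference of their data, as long as both stay in a compact set. With (c) this gives (a).

For (d), the second constraint is equivalent to $Y_{vv}-Y_vZ_v+2w_v^2=0$. Differentiate the left side in $u$, using (1.1), $A=e^Z/r$ and $q_v=-4fw_v$. All terms cancel. By (A.1), the computation is valid for almost every $v$. The first constraint is symmetric. ∎

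Suppose two solutions on adjacent rectangles agree on the common side, and their transversal derivatives of $r$ agree at one point of it. By (A.1), these derivatives agree along the whole side. The two pieces then form a solution of (1.1)–(1.2) on the union.

## Appendix B: Estimates in the far region

Let $M(d)\le M_0$ and $R\ge4M_0$. On any null segment in $\mathcal E\cap\{r\ge R\}$ we have $N\ge1/2$, so (1.4) gives
$$\int w_r^2\,dr\le2M_0,\qquad\int qr^{-2}\,dr\le2M_0.\tag{B.1}$$
By (1.2), $\log S$ varies by at most $4M_0/R$ along such a segment if it is ingoing. The same holds for $\log(A/r_v)$ if it is outgoing.

**Lemma B.1.** *Given $M_0$ and $\ell_0$, there are $R_*$ and $C_*$ with the following property. Let $p\in\mathcal E$ satisfy $r(p)=R\ge R_*$ and $|w(p)|\le2$. On an outgoing segment from $p$, with $r\in[R,R+\ell]$ and $\ell\le\ell_0$, prescribe new data $\hat w$ with $\hat w(R)=w(p)$ and $\|\hat w'\|_{L^2}\le1$. On the ingoing ray through $p$ keep the given solution.*

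*Then the solution with these data exists back to $u=0$ and has $r_v>0$. Along its side $u=0$, the radius increases by at most $2\ell$, and*
$$\|w_r\|_{L^2(dr)}\le2\|\hat w'\|_{L^2}+C_*R^{-1/4}.$$

*Proof.* Constants may depend on $M_0$ and $\ell_0$. In place of $-u$, use as coordinate the radius $\rho\ge R$ on the ingoing side. Use $v=r-R\in[0,\ell]$ on the outgoing side. Then $A(p)=1/N(p)$, and (1.2) gives $A=1+O(1/R)$ on both sides. By (B.1), on the ingoing side
$$w^2\le C\rho,\qquad\int(1+w^4)\rho^{-2}d\rho\le C.$$

We use a continuity argument in $v$, with the assumptions
$$\tfrac12\le A\le2,\qquad\tfrac12\le r_v\le2,\qquad|w(\rho,v)-w(\rho,0)|\le\sqrt{\ell_0}+1.$$
They imply $r=\rho+O(1)$, $q/r^2\le C$ and $\int qr^{-2}d\rho\le C$. By Hölder's inequality, $\int|f|r^{-2}d\rho\le CR^{-1/4}$.

The second equation of (1.1) now gives
$$w_v(\rho,v)=\hat w'(R+v)+O(R^{-1/4}).$$
The third gives $Z(\rho,v)-Z(\rho,0)-Z(R,v)+Z(R,0)=O(1/R)$, and hence $A=1+O(1/R)$. The first gives
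$$rr_v=R+v+\int_R^\rho A\Big(1-\frac q{r^2}\Big)d\rho'=\rho\,\big(1+O(1/R)\big).$$
For large $R$, these estimates show that the assumptions hold at $v=0$, and they improve the assumptions afterwards. Lemma A.1(c) gives existence, and the stated bounds follow. ∎

The last lemma uses the weighted energy identity of Dafermos and Rodnianski [11].

**Lemma B.2.** *Let $d\in\mathcal D$.*

1. *If the solution settles down to Schwarzschild and the datum satisfies $\int r\,w'^2\,dr<\infty$, then $M_B(u)\to r_+/2$ as $u\to u_H$.*
2. *If $u_1<u_H(d)$ and $d_j\to d$, then $u_1<u_H(d_j)$ for large $j$, and $\limsup_j M_B(u_1;d_j)\le M_B(u_1;d)$.*

*Proof.* Take $M_0>M(d)$ and a large $R>r_0$. Choose $v$ so that $A$ is constant on $u=0$ and $r_v(0,v)\to1$. By the remarks after (B.1), in $\mathcal E\cap\{r\ge R\}$ we have $S=1+O(1/R)$ and $r_v=1+O(1/R)$. Moreover, $|r_u|=NA/r_v$ varies by a factor $1+O(1/R)$ along each outgoing ray there.

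Since $Z_v=r_v/r$ on $u=0$, the third equation of (1.1) gives $Z_v\le(1+O(1/R))/r$. For $P:=A/r^2=e^Z/r^3$ we conclude that
$$P_v\le0,\qquad (rP)_v\le-P/2.$$
The wave equation gives $\partial_u(w_v^2)=-Pq_v/2$. Using $P=S|r_u|/r^2$ and (1.3), we obtain
$$\partial_u(w_v^2)+\tfrac12\partial_v(Pq)\le0,\tag{B.2}$$
$$\partial_u(rw_v^2)+\tfrac12\partial_v(rPq)\le-|r_u|w_v^2-\tfrac14Pq\le-\tfrac14|r_u|\,m_v.\tag{B.3}$$

(1) Let $v_R(u)$ be the value of $v$ at which the ray $u<u_H$ crosses $r=R$. Then $v_R(u)\to\infty$ as $u\to u_H$. Put $d\mu=|r_u(u,v_R(u))|\,du$. Along $r=R$ we have $d\mu=r_v\,dv$, so $\mu([0,u_H))=\infty$.

Integrate (B.3) over $\{0\le u\le u_2,\ r\ge R\}$ and drop the boundary terms of favorable sign:
$$\int_0^{u_2}\big(M_B(u)-m|_{r=R}\big)\,d\mu\le C\int_{u=0}r\,w'^2\,dr+C\int_0^{u_2}q|_{r=R}\,d\mu.$$
By (1.6), $q\to0$ and $m\to r_+/2$ along $r=R$. Divide by $\mu([0,u_2])$ and let $u_2\to u_H$. Since $M_B$ is nonincreasing and $M_B\ge m|_{r=R}$, the claim follows.

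(2) Take a rectangle with corner at the origin whose opposite corner lies on $u=u_1$ at a radius greater than $R$. On it the solutions converge, together with $r_u$, $r_v$ and $m$. By Lemma 4.1(2), $u_1<u_H(d_j)$ for large $j$.

In the strip $0\le u\le u_1$ beyond this rectangle, $|r_u|$ is bounded uniformly in $j$. So $r$ changes by a bounded amount across the strip. By (B.1), so does $w$.

Let $p_\rho$ be the point where $u=u_1$ meets the ingoing ray leaving $u=0$ at a large radius $\rho$. Integrate (B.2) over the part of the strip beyond that ray, and use (1.3). Writing $w_j$ for the function in the datum $d_j$, we get
$$M_B(u_1;d_j)-m_j(p_\rho)\le C\int_\rho^\infty\Big(w_j'^2+\frac{1+w_j^4}{r^2}\Big)dr+C\,\frac{1+w_j(\rho)^4}{\rho^2},$$
with $C$ independent of $j$ and $\rho$. As $j\to\infty$ we have $m_j(p_\rho)\to m(p_\rho)\le M_B(u_1;d)$, and the right side converges to the same expression for $w$. That expression tends to zero as $\rho\to\infty$, because $w'\in L^2$ implies $w(\rho)^2=o(\rho)$. ∎
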